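\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{pro}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{df}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathcal E}
\newcommand{\Rr}{\mathcal R}
\newcommand{\N}{\mathcal N}
\newcommand{\Hh}{\mathcal H}
\newcommand{\Pp}{\mathcal P}
\newcommand{\nd}{\medskip\noindent}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}

\title[Inertial motion of N\'eel walls]{Inertia and a limiting speed for N\'eel walls in the Landau-Lifshitz-Gilbert equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the law of motion of any finite number of straight N\'eel walls from the Landau-Lifshitz-Gilbert equation, in a thin-film limit where the rescaled damping stays bounded or vanishes. The walls are massive particles with a limiting speed. They interact through the renormalized energy of Ignat and Moser and can be driven by a spin-polarized current. Their kinetic Lagrangian is $-\frac M2\log(1-\dot a^2)$, with an explicit mass $M$. The law holds for all speeds below the limiting one, until two walls collide or a wall reaches the edge of the sample.
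\end{abstract}

\maketitle

\section{Introduction and main results}

This paper determines how N\'eel walls move under the Landau-Lifshitz-Gilbert (LLG) equation in a thin film. C\^ote, Ignat and Miot \cite{CIM} introduced a joint limit in which the film becomes thin and the walls become sharp, and proved that nothing moves on a short time scale. Ignat and Moser \cite{IM1} then computed the interaction energy of the walls, with an effective law of motion as one of their stated goals. We find this law for the damping and the current considered in \cite{CIM}. It is of second order in time, and it does not reduce to Newton's law with a constant mass.

\subsection{A model for straight walls in a thin film}
We use the energy of \cite{CIM} for magnetizations that depend only on the variable $x=x_1\in\omega:=(-1,1)$ normal to the walls. Fix $c\in(-1,1)$ and an integer $N\ge1$. The admissible maps are the $m\in H^1(\omega,\mathbb S^2)$ with
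\be\label{bc}
m(-1)=(c,-\sqrt{1-c^2},0),\qquad m(1)=(c,(-1)^{N+1}\sqrt{1-c^2},0).
\ee
Their energy per unit length is
\[
E_\delta(m)=\int_\omega\Big(|m_x|^2+\frac{m_3^2}{\eps^2}\Big)dx+\frac1{2\delta}[m_1-c]^2 .
\]
Here $m_1-c$ is extended by zero and $[f]^2=\int_\R f\,|\partial_x|f\,dx$. We identify $f$ with its harmonic extension to the upper half-plane $\R^2_+$, so that $[f]^2=\int_{\R^2_+}|\nabla f|^2$. We let $\delta\to0$ and assume throughout that
\[
0<\eps=\eps(\delta)\le\delta .
\]
This includes the regime of \cite{CIM}, where $\eps$ is exponentially small.

\nd{\bf N\'eel walls.} Fix signs $d_1,\dots,d_N\in\{\pm1\}$ and let
\[
\gamma_k=d_k-c,\qquad M_k=\frac\pi2\gamma_k^2,\qquad \mathcal A=\{a:\,-1<a_1<\dots<a_N<1\}.
\]
We say that $m$ \emph{has its walls at} $a\in\mathcal A$ if $m_2$ vanishes exactly at the points $a_k$, changes sign at each of them, and $d_km_1(a_k)>0$. The corresponding sharp configuration is $m^a=(c,\pm\sqrt{1-c^2},0)$, where the sign is negative on $(-1,a_1)$ and changes at each $a_k$.

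A wall consists of a core of width $w$ and two logarithmic tails (see \cite{Me1,IM1}). We define $L\sim|\log\delta|$, $w$ and $\Lambda$ by
\[
w=\delta L=e^{-L},\qquad \Lambda=\delta L^2,
\]
and we normalize the energy as $\E_\delta=\frac\Lambda2E_\delta$. Its divergent part is
\[
e_\delta=\sum_k\frac{M_k}2\Big(L+\log\frac2{|\gamma_k|}-c_*\Big),
\]
where $c_*$ is the universal constant in \eqref{cstar}. The interaction of the walls is described by the renormalized energy of \cite{IM1}, which in our normalization is
\[
W(a)=-\frac\pi4\sum_k\gamma_k^2\log(2-2a_k^2)-\frac\pi4\sum_{k\ne l}\gamma_k\gamma_l\,G(a_k,a_l),
\]
\[
G(x,x')=\log\frac{1-xx'+\sqrt{(1-x^2)(1-x'^2)}}{|x-x'|}.
\]
Extended by zero for $|x|\ge1$, $G$ is the classical Green function: $|\partial_x|G(\cdot,x')=\pi\boldsymbol\delta_{x'}$ in $\omega$.

\nd{\bf Optimality of moving walls.} If $\E_\delta(m)=O(L)$, then $m_3$ is uniformly small (see \eqref{m3}), and we write
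\[
m=(\sqrt n\cos\varphi,\sqrt n\sin\varphi,\eps p),\qquad n=1-m_3^2 .
\]
The \emph{momentum density} of $m$ is $\Pp_\delta(m)=-\Lambda\,p\,\varphi_x$. For $a\in\mathcal A$ and velocities $V\in(-1,1)^N$, set
\[
\Pp(a,V)=\sum_k\frac{M_kV_k}{1-V_k^2}\,\boldsymbol\delta_{a_k},\qquad
\Hh(a,V)=\sum_kM_k\Big(\frac{V_k^2}{1-V_k^2}+\frac12\log(1-V_k^2)\Big)+W(a).
\]
Our first result identifies $\Hh$ as the least energy of walls with given positions and momenta.

\begin{thm}\label{thm:static}
Let $(a,V)\in\mathcal A\times(-1,1)^N$. Suppose that $m_\delta$ has its walls at $a$, that $\E_\delta(m_\delta)\le e_\delta+O(1)$, and that $\Pp_\delta(m_\delta)\rightharpoonup\Pp(a,V)$ as measures. Then
\[
\liminf_{\delta\to0}\big(\E_\delta(m_\delta)-e_\delta\big)\ge\Hh(a,V).
\]
There is such a family for which $\E_\delta(m_\delta)-e_\delta\to\Hh(a,V)$.
\end{thm}

For $V=0$ this corresponds to the static expansion in \cite[Theorem 1]{IM1}.

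\subsection{Dynamics. The law of motion}
As in \cite{CIM,KMM}, we consider the equation with a spin-polarized current $v$:
\be\label{LLG}\tag{LLG}
m_t+\alpha\,m\times m_t+\beta\,m\times\nabla E_\delta(m)+v\,m_x=m\times v\,m_x\quad\text{in }(0,\infty)\times\omega,
\ee
where $\nabla E_\delta(m)=-2m_{xx}+\big(\frac1\delta|\partial_x|(m_1-c),0,\frac{2m_3}{\eps^2}\big)$. The condition \eqref{bc} is imposed at all times. The dynamical part of \cite{CIM} replaces the nonlocal operator by a variant built on the Dirichlet Laplacian. We keep the operator given by $E_\delta$.

\begin{df}
A weak solution is a map $m\in L^\infty_{\rm loc}([0,\infty),H^1(\omega,\mathbb S^2))$ with $m_t\in L^2_{\rm loc}([0,\infty),L^2(\omega))$ that satisfies \eqref{bc} and solves \eqref{LLG} in distributions.
\end{df}

For $\alpha>0$, weak solutions are given by the classical construction \cite{AS} (see also \cite{CIM}), in which the nonlocal term is of lower order. Our results apply to every weak solution.

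\nd{\bf Regime.} We assume that
\be\label{regime}
\alpha=\nu\eps,\qquad\beta=\frac\eps2,\qquad v=\eps u,\qquad 0\le\nu=\nu(\delta)\to\nu_0\in[0,\infty).
\ee
The function $u\in C^1([0,\infty)\times\overline\omega)$ is fixed, and $u\equiv0$ if $\nu_0=0$. In \cite{CIM} one has $\beta=\lambda\eps$ and $|v|^2\le\alpha\beta$, with $\nu$ fixed and $\lambda=o(\sqrt{\delta|\log\delta|})$. Thus \eqref{regime} is the same scaling with $\lambda$ of order one. The value $\lambda=\frac12$ only fixes the unit of time.

The limit system is
\be\label{ODE}
\frac d{dt}\Big(\frac{M_k\dot a_k}{1-\dot a_k^2}\Big)+M_k\,\frac{\nu_0\dot a_k+u(t,a_k)}{1-\dot a_k^2}=-\frac{\partial W}{\partial a_k}(a),\qquad k=1,\dots,N.
\ee

\begin{thm}\label{thm:dyn}
Assume \eqref{regime}. Let $a:[0,T]\to\mathcal A$ solve \eqref{ODE}, with $V:=\dot a\in(-1,1)^N$. There exist $\eta_0,C>0$ with the following property. Let $0\le\eta\le\eta_0$, and let $m_\delta$ be weak solutions of \eqref{LLG} such that $m_\delta(0)$ has its walls at $a(0)$ and
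\be\label{prep}
\Pp_\delta(m_\delta(0))\rightharpoonup\Pp(a(0),V(0)),\qquad
\limsup_{\delta\to0}\big(\E_\delta(m_\delta(0))-e_\delta\big)\le\Hh(a(0),V(0))+\eta .
\ee
Then
\[
\limsup_{\delta\to0}\ \sup_{0\le t\le T}\|m_\delta(t)-m^{a(t)}\|_{L^1(\omega)}\le C\sqrt\eta .
\]
If $\eta=0$, then moreover, for every $t\in[0,T]$,
\[
\Pp_\delta(m_\delta(t))\rightharpoonup\Pp(a(t),V(t)),\qquad \E_\delta(m_\delta(t))-e_\delta\to\Hh(a(t),V(t)).
\]
\end{thm}

By Theorem \ref{thm:static}, data with $\eta=0$ exist for all initial positions and all initial speeds less than $1$. For $\nu_0=0$, \eqref{ODE} is the Euler-Lagrange system of
\[
-\sum_k\frac{M_k}2\log(1-\dot a_k^2)-W(a).
\]
The speed is limited as for a relativistic particle, but the Lagrangian is not the Lorentz one. The proof also shows that the core of a moving wall contracts by the factor $1-\dot a_k^2$, and not by its square root.

For one wall, the law does not depend on the wall angle.

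\begin{cor}\label{cor}
Let $N=1$. For any $a(0),\dot a(0)\in(-1,1)$, the solution of
\[
\frac d{dt}\Big(\frac{\dot a}{1-\dot a^2}\Big)+\frac{\nu_0\dot a+u(t,a)}{1-\dot a^2}+\frac a{1-a^2}=0
\]
is global. For data as in Theorem \ref{thm:dyn} with $\eta=0$, we have $m_\delta(t)\to m^{a(t)}$ in $L^1(\omega)$, locally uniformly in $t\ge0$.
\end{cor}

In particular, take $u=0$ and a wall initially at rest away from the center. Rescaling time shows that, with $\beta=\lambda\eps$, it stays at rest whenever $\lambda\to0$, and that it moves when $\lambda$ is a positive constant. For these data the critical time scale is therefore $\lambda\sim1$.

\nd{\bf Related results.} Capella, Melcher and Otto \cite{CMO} derived a damped wave equation from \eqref{LLG} as $\eps\to0$ with $\delta$ \emph{fixed}, and constructed traveling walls for weak applied fields (see also \cite{Me2}). Time-periodic motions and the stability of static and slowly moving walls were studied in \cite{Hu,CMMP1,CMMP2,CLMMP}. These works concern a single wall close to rest, at fixed $\delta$. The static interaction of walls as $\delta\to0$ was analyzed in \cite{DKMO,IM1,IM2}. We know of no earlier derivation of an inertial law for interacting N\'eel walls.

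Our strategy combines three known ideas. The first is to propagate an excess energy and to read the force from the stress tensor, as is done for vortices \cite{Je1,Lin,KMM}. The second is the energy-momentum method with modulation \cite{GSS,We}. The third is the use of duality to bound the stray-field energy \cite{DKO,IO,IM1}. Defects moving at finite speed in local, Lorentz invariant equations were treated in \cite{Je2}.

Two difficulties are specific to N\'eel walls. The inertia comes from the core, which carries only a fraction $1/L$ of the energy, so the core must be controlled through a nonlocal energy that is much larger. Also, the equation has no Lorentz symmetry to relate velocity and momentum. We replace that symmetry by a dilation identity, which is effective because the seminorm $[\,\cdot\,]$ is scale invariant.

Theorem \ref{thm:dyn} concerns the solutions of the two-dimensional problem that do not depend on $x_2$. We do not prove that they are stable under $x_2$-dependent perturbations, and we do not treat collisions.

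\medskip
Section \ref{sec:static} proves Theorem \ref{thm:static} together with a coercivity estimate. Section \ref{sec:balance} collects the balance laws, and Section \ref{sec:dyn} proves Theorem \ref{thm:dyn}. The profile of the core is constructed in the Appendix. Constants $C$ never depend on $\delta$, and we often omit the index $\delta$.

\section{Optimality of moving N\'eel walls}\label{sec:static}

We use the scalar product $(g,h)=\Lambda\int_\omega g\cdot h\,dx$ and its norm $\|\cdot\|$. With $f=L(m_1-c)$ and $A=\|m_x\|^2+\|p\|^2$, we have
\be\label{m3}
\E=\frac12A+\frac14[f]^2,\qquad \|m_3\|_\infty^2\le\frac\eps\Lambda A\le\frac A{L^2}.
\ee
Also $|m_x|^2=n\varphi_x^2+m_{3,x}^2/n$. For a function $Y$ on $\omega$, we write $\Pi[Y]=-(Yp,\varphi_x)$.

The core is described by the following lemma, which is proved in the Appendix.

\begin{lem}\label{lem:core}
There exist a smooth odd function $\vartheta$ and a smooth, even, bounded function $\rho\ge0$ on $\R$ such that
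\be\label{core}
-\vartheta''=\rho\,\vartheta,\qquad \vartheta^2(y)=\frac1\pi\int_\R\log\frac{|y-y'|}{|y'|}\,\rho(y')\,dy',\qquad\int_\R\rho=\pi .
\ee
For $y>0$ one has $0<y\vartheta'(y)\le\vartheta(y)$ and $\int_y^\infty\rho\le1/y$. Moreover, $\vartheta^2(y)=\log|y|+O(1)$ at infinity, $\vartheta''\in L^2(\R)$, and
\[
\int_\R\vartheta'^2=\int_\R\rho\,\vartheta^2=\frac\pi2 .
\]
\end{lem}

The constant in $e_\delta$ is
\be\label{cstar}
c_*=\frac1{\pi^2}\iint\log\frac1{|y-y'|}\,\rho(y)\rho(y')\,dy\,dy'.
\ee

\nd{\bf Notation.} Let $(a,V)$ range over a compact subset of $\mathcal A\times(-1,1)^N$. All estimates below are uniform on this set. Choose $r_0>0$ such that the intervals $|x-a_k|\le4r_0$ are disjoint and contained in $\omega$. Fix $\chi\in C_c^\infty(-3,3)$ with $0\le\chi\le1$ and $\chi=1$ on $[-2,2]$, and put
\[
\chi_k=\chi\Big(\frac{x-a_k}{r_0}\Big),\quad X=\sum_kV_k\chi_k,\quad \kappa_k=1-V_k^2,\quad \mu_k=\frac{|\gamma_k|}{2\kappa_k},\quad I_k=\frac{M_k}{\kappa_k}.
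\]
Let $j_k$ be integers with $(-1)^{j_k}=d_k$, and let $\sigma_k\in\{\pm1\}$. Given \emph{centers} $z_k$ with $|z_k-a_k|\le r_0$, the actual and the ideal cores are
\[
\Phi_k(y)=\sqrt L\,\big(\varphi(z_k+wy)-j_k\pi\big),\qquad\Theta_k(y)=\sigma_k\sqrt{2|\gamma_k|}\,\vartheta(\mu_ky).
\]
For $\zeta\in L^2(\R)$ we write $\zeta^{(k)}(x)=\frac1{w\sqrt L}\,\zeta\big(\frac{x-z_k}w\big)$. This rescaling turns the $L^2(dy)$ norm into $\|\cdot\|$, and $\varphi_x=(\Phi_k')^{(k)}$. We put $\psi_k=(\Theta_k')^{(k)}$ and note that $\int_\R\Theta_k'^2=I_k$.

On $\omega_k=(z_k-r_0,z_k+r_0)$ we have $X=V_k$. The ideal stray field is given by
\[
\rho_k(x)=\frac{\mu_k}w\,\rho\Big(\mu_k\frac{x-z_k}w\Big)\mathbf 1_{\omega_k}(x),\qquad
F=\frac1\pi\sum_k\gamma_k\int G(\cdot,x')\rho_k(x')\,dx'.
\]
Outside any fixed neighborhood of $z_k$, $\rho_k$ has mass $O(w)$ and density $O(1/w)$. The potential of this part is $O(wL)$, and its energy is $O(w^2L)$. Hence, if $U_r$ denotes $\R^2_+$ minus the disks of radius $r$ around the centers,
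\be\label{Fstar}
\nabla F-\nabla\sum_k\gamma_kG(\cdot,z_k)\to0\quad\text{in }L^2(U_r),\qquad\text{for each fixed }r>0.
\ee

Finally, the \emph{excess} $\Rr$ and the \emph{deviation} $D\geq0$ are defined by
\begin{align*}
\Rr&=\E-\Pi[X]-e_\delta-\sum_k\frac{M_k}2\log\kappa_k-W(z),\\
D^2&=\|p+X\varphi_x\|^2+\|m_{3,x}\|^2+\Big\|\varphi_x-\sum_k\psi_k\Big\|^2 .
\end{align*}

\begin{pro}\label{pro:coer}
Assume that $\E\le e_\delta+C_0$, and that $\Phi_k(0)=0$ and $\pm\sigma_k\Phi_k(\pm1)>0$ for all $k$. Then, for small $\delta$,
\begin{gather}
A\le C,\qquad\|m_3\|_\infty\le C/L,\qquad \E\ge e_\delta-C,\label{apriori}\\
D^2+[f-F]^2\le C\,\Rr+o(1).\label{coer}
\end{gather}
Moreover, $|m_1-c|\le C_r/\sqrt L$ at all points at distance at least $r>0$ from the centers.
\end{pro}

\begin{proof}
\emph{Step 1. Duality.} Since $|\partial_x|F=\sum_k\gamma_k\rho_k$ in $\omega$,
\[
\frac14[f]^2=\frac14[f-F]^2+\frac12\sum_k\gamma_k\int f\rho_k-\frac14[F]^2 .
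\]
We have $\gamma_kf=L\gamma_k^2-|\gamma_k|L(1-d_km_1)$ and $\int\rho_k=\pi+O(w)$. The formula for $G$ gives
\[
\frac14[F]^2=\sum_k\frac{M_k}2(L+\log\mu_k+c_*)-W(z)+o(1).
\]
Therefore
\be\label{dual}
\frac14[f]^2=\frac14[f-F]^2+e_\delta+\sum_k\frac{M_k}2\log\kappa_k+W(z)-\sum_k\frac{|\gamma_k|}2\int L(1-d_km_1)\rho_k+o(1).
\ee

\emph{Step 2. The core.} Define
\[
S_k=\frac{\kappa_k}2\int_{|y|<r_0/w}\Phi_k'^2\,dy-\frac{|\gamma_k|}2\int L(1-d_km_1)\rho_k\,dx .
\]
We have $L(1-d_km_1)\le\frac12\Phi_k^2+Lm_3^2$ and $\frac{|\gamma_k|}4=\frac{\kappa_k\mu_k}2$. Also $-\Theta_k''=\mu_k^2\rho(\mu_ky)\Theta_k$. Write $\Phi_k=q\,\Theta_k$ and integrate by parts on each side of $y=0$. There is no boundary term at $0$, because $\Phi_k(0)=0$. The terms at $y=\pm r_0/w$ are nonnegative, because $\Theta_k'/\Theta_k$ has the sign of $y$. Thus
\be\label{ground}
S_k\ge\frac{\kappa_k}2\int\big(\Phi_k'^2-\mu_k^2\rho(\mu_ky)\Phi_k^2\big)-\frac{CA}L\ge\frac{\kappa_k}2\int\Theta_k^2\,q'^2-\frac{CA}L ,
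\ee
where the integrals are over $|y|<r_0/w$.

\emph{Step 3. Proof of \eqref{apriori}.} By \eqref{m3}, $A\le CL$ and $m_3^2\le C/L$. Steps 1 and 2 are valid for any fixed values $\kappa_k\in(0,1]$. Applied with $\kappa_k=\frac12$, they give
\[
\E\ge\frac12A-\frac14\|\varphi_x\|^2-\frac{CA}L+e_\d[1]{}-C\ge\frac18A+e_\delta-C .
\]
Together with \eqref{m3}, this yields \eqref{apriori}.

\emph{Step 4. Proof of \eqref{coer}.} We return to $\kappa_k=1-V_k^2$. Completing a square and using \eqref{dual} and \eqref{apriori}, we get
\be\label{decomp}
\Rr=\frac12\|p+X\varphi_x\|^2+\frac12\|m_{3,x}\|^2+\frac\Lambda2\int_{\omega\setminus\bigcup\omega_k}(1-X^2)\varphi_x^2+\frac14[f-F]^2+\sum_kS_k+o(1).
\ee
By \eqref{ground}, each term on the right is bounded above by $C\Rr+o(1)$. Since $\psi_k$ is negligible outside $\omega_k$, it remains to estimate $\Phi_k'-\Theta_k'$. We work on $0<y<R:=r_0/w$ and omit $k$. The other side is identical.

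We claim that
\be\label{hardy}
\int_0^R\Theta'^2\,(q-q(1))^2\le C\int_0^R\Theta^2q'^2 .
\ee
On $(0,1)$ this is Hardy's inequality, since $|\Theta|\asymp y$ there. On $(1,R)$ we use Muckenhoupt's criterion \cite{Mu}: the inequality holds, uniformly in $R$, provided that
\[
\sup_{y>1}\ \int_y^\infty\Theta'^2\ \int_1^y\Theta^{-2}<\infty .
\]
This is true because $\Theta^2\asymp\log(1+y)$ and $|\Theta'|\le|\Theta|/y$ for $y\geq1$.

Now $\Phi'-q(1)\Theta'=\Theta q'+\Theta'(q-q(1))$, so \eqref{hardy} gives
\[
\int_0^R|\Phi'-q(1)\Theta'|^2\le C\Rr+o(1).
\]
To determine $q(1)$, observe that by \eqref{core} and \eqref{apriori},
\[
(f-F)(z+wy)=\text{const}-\frac d2\big(\Phi^2-\Theta^2\big)(y)+o(1)\qquad\text{for }|y|\le1 .
\]
The scale invariant Poincar\'e inequality bounds the variance of the left side over $(0,1)$ by $C[f-F]^2$. Since $\Theta^2$ is not constant and $\Phi$ is bounded on $(0,1)$, we obtain $|q(1)^2-1|^2\le C\Rr+o(1)$. By assumption $q(1)>0$, so the same bound holds for $|q(1)-1|^2$. This proves \eqref{coer}.

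\emph{Step 5. The tails.} By \eqref{apriori} we have $\Rr\le C$, hence $[f-F]\le C$. As $f-F$ vanishes outside $\omega$, its mean over any interval of length $w$ is $O(\sqrt L)$. Away from the centers $F$ is bounded. Finally, the oscillation of $m$ on such an interval is at most $\sqrt{wA/\Lambda}\le C/\sqrt L$. The last assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:static}]
Take $z=a$. The integers $j_k$ and the signs $\sigma_k$ are determined by $d$ and by the signs of $m_2$, once $\varphi(-1)$ is fixed. Proposition \ref{pro:coer} applies, and $\Pi[X]\to\sum_kV_k^2I_k$. Hence $\Rr=\E-e_\delta-\Hh(a,V)+o(1)$, and the lower bound follows from \eqref{coer}.

For the upper bound, let $B_k$ be the logarithmic potential of the untruncated charge:
\[
B_k(x)=\frac1\pi\int_\R\log\frac1{|x-a_k-wy/\mu_k|}\,\rho(y)\,dy=B_k(a_k)-\vartheta^2\Big(\mu_k\frac{x-a_k}w\Big).
\]
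Then $B_k(a_k)=L+O(1)$. The function $G(\cdot,x')+\chi_k\log|\cdot-x'|$ depends continuously on $x'\in\omega_k$ in $H^{1/2}(\R)$. The truncated part of the charge has a potential that is bounded in $H^1_{\rm loc}$ and tends to zero locally uniformly. Consequently
\[
F=\sum_k\gamma_k\chi_kB_k+b+o(1)\quad\text{in }H^{1/2}(\R),
\]
for a fixed $b$ supported in $\overline\omega$.

Let $\varsigma>0$. Points have zero $H^{1/2}$ capacity, so there is $\tilde b\in C_c^\infty(\omega\setminus\{a_1,\dots,a_N\})$ with $[b-\tilde b]\le\varsigma$. Put
\[
\tilde f=\sum_k\tilde\gamma_k\chi_kB_k+\tilde b,\qquad\tilde\gamma_k=\frac{\gamma_kL}{B_k(a_k)}=\gamma_k+O(1/L).
\]
Since $[\chi_kB_k]=O(\sqrt L)$, we have $[\tilde f-F]\le\varsigma+o(1)$. Define $\varphi$ by $\cos\varphi=c+\tilde f/L$, with $\sin\varphi$ changing sign at each $a_k$. Near $a_k$,
\[
L(1-d_k\cos\varphi)=|\tilde\gamma_k|\,\vartheta^2(\mu_ky),\qquad 1+d_k\cos\varphi\ge1-|c|-o(1).
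\]
So $\Phi_k'\to\Theta_k'$ in $L^2$ there, by dominated convergence. Away from the walls, $\tilde f=O(1)$ and $\tilde f_x=O(L)$, so this region does not contribute to $\|\varphi_x\|$.

Finally, take $p=-\sum_kV_k\zeta_k^{(k)}$, where $\zeta_k\in C_c^\infty(\R)$ is $\varsigma$-close to $\Theta_k'$ in $L^2$. Then $\|m_{3,x}\|\to0$ and $[f-\tilde f]\to0$, and
\[
S_k\to\frac{M_k}2-\frac{\gamma_k^2}2\int\rho\,\vartheta^2=0 .
\]
By \eqref{decomp}, $\Rr\le C\varsigma^2+o(1)$. The momentum density is correct up to $O(\varsigma)+o(1)$. We conclude by letting $\varsigma\to0$ slowly.
\end{proof}

\section{Balance laws}\label{sec:balance}

Let $m$ be a weak solution. The equation shows that $m\times m_x\in L^2_{\rm loc}H^1$. Since $m_x=(m\times m_x)\times m$, we get $m\in L^2_{\rm loc}H^2$, and hence $m\in C([0,\infty),H^1)$. This regularity justifies the computations below. They are carried out on a time interval where \eqref{apriori} holds.

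Taking the cross product of \eqref{LLG} with $m$, we find
\be\label{LLG2}
m\times(m_t+\eps u\,m_x)=\eps\Big(\nu m_t-u\,m_x+\frac12(\nabla E_\delta)^{\rm tan}\Big),
\ee
where the superscript denotes the projection onto $m^\perp$. In the variables $(\varphi,p)$, this reads
\begin{align}
p_t+\eps up_x&=(n\varphi_x)_x+\frac{m_2}{2w}|\partial_x|f-n(\nu\varphi_t-u\varphi_x),\label{eqp}\\
\varphi_t+\eps u\varphi_x&=p+\eps\Big\{\frac{\nu m_{3,t}-um_{3,x}}n-\Big(\frac{m_{3,x}}n\Big)_x+\frac{m_3m_{3,x}^2}{n^2}-m_3\varphi_x^2-\frac{m_1m_3}{2wn}|\partial_x|f\Big\}.\label{eqphi}
\end{align}
The second equation identifies $p$ with $\varphi_t$ in the following weak sense.

\begin{lem}\label{lem:p}
For every $g\in H^1_0(\omega)$ and almost every time,
\[
|(g,\varphi_t-p)|\le C\|\eps g_x\|\,\|m_{3,x}\|+\frac CL\,(1+\nu\|m_t\|)\big(\|g\|+\|\eps g_x\|\big).
\]
\end{lem}

\begin{proof}
Multiply \eqref{eqphi} by $\Lambda g$ and integrate. The second-order term gives the first term on the right. The terms containing $u$ or $\nu$ are bounded by $C\eps(1+\nu\|m_t\|)\|g\|$. The two cubic terms are bounded by $C\eps\|g\|_\infty$, and
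\[
\eps^2\|g\|_\infty^2\le\frac\eps\Lambda\|g\|\,\|\eps g_x\|\le L^{-2}\|g\|\,\|\eps g_x\| .
\]
For the last term, use $\eps/w\le1/L$, $|m_3|\le C/L$ and $\big\||\partial_x|f\big\|\le L\|m_x\|$.
\end{proof}

A direct computation gives
\be\label{jac}
(m\times m_t)\cdot m_x=\eps\big\{(p\varphi_t)_x-(p\varphi_x)_t\big\}.
\ee
Multiplying \eqref{LLG2} by $m_t$, we obtain the \emph{energy balance}
\be\label{energy}
\dot\E=-(\nu m_t-um_x,m_t)+(u\,m\times m_x,m_t).
\ee
Now let $Y(t,x)$ have compact support in $x\in\omega$. Multiplying \eqref{LLG2} by $Ym_x$ and using \eqref{jac}, we obtain the \emph{momentum balance}
\be\label{mom}
\frac d{dt}\Pi[Y]=\Pi[Y_t]+(Y_xp,\varphi_t)+\frac\Lambda2\int Y_x\big(|m_x|^2-p^2\big)+(\nu m_t-um_x,Ym_x)+\frac12\int Yf_x\,|\partial_x|f .
\ee

To treat the last term, extend $Y$ to $\R^2_+$ as $\mathbf Y=(Y(x),x_3Y_x(x))\,\chi(x_3)$, where $x_3$ is the vertical variable. Green's formula gives $\int Yf_x|\partial_x|f=\mathcal B_Y(f,f)$, where
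\[
\mathcal B_Y(f,h)=\frac12\int_{\R^2_+}\nabla f\cdot\big(\nabla\mathbf Y+\nabla\mathbf Y^T-(\operatorname{div}\mathbf Y)\,\mathrm{Id}\big)\nabla h .
\]
If $Y$ is affine near a center, then $\mathbf Y$ is conformal there and the integrand vanishes. So $\mathcal B_Y$ does not see the cores.

\begin{lem}\label{lem:force}
If $Y$ is affine on a fixed neighborhood of each center, then
\[
\frac12\mathcal B_Y(F,F)=-\sum_k\Big(Y(z_k)\,\partial_kW(z)+\frac{M_k}2Y_x(z_k)\Big)+o(1).
\]
\end{lem}

\begin{proof}
We have
\[
\mathcal B_Y(F,F)=\frac1\pi\sum_{k,l}\gamma_k\gamma_l\iint Y(x)\,\partial_xG(x,x')\,\rho_k(x)\rho_l(x')\,dx\,dx'.
\]
For $k=l$, the singular part $-1/(x-x')$ of $\partial_xG$ contributes, after symmetrization,
\[
-\frac{\gamma_k^2}{2\pi}\iint\frac{Y(x)-Y(x')}{x-x'}\rho_k(x)\rho_k(x')\,dx\,dx'=-M_kY_x(z_k)+o(1).
\]
The remaining kernels are smooth, and $\rho_k$ concentrates at $z_k$ with mass $\pi$. They contribute $-2\sum_kY(z_k)\partial_kW(z)+o(1)$.
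\end{proof}

\section{Asymptotics of the Landau-Lifshitz-Gilbert equation}\label{sec:dyn}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
We use the notation of Section \ref{sec:static}, with $(a,V)=(a(t),V(t))$ the given solution of \eqref{ODE}. Note that $V\in C^2([0,T])$. The integers $j_k$ and the signs $\sigma_k$ are those of the initial data. By \eqref{regime}, $\nu+\|u\|_{C^1}\le C\sqrt\nu$ for small $\delta$.

\medskip
\emph{Step 1. Modulated centers.} Fix an even function $\zeta_0\in C_c^\infty(-1,1)$ with $\zeta_0\ge0$ and $\zeta_0\not\equiv0$. We use centers $\xi_k(t)$ defined by
\be\label{mod}
\int\zeta_0(y)\,\Phi_k(t,y)\,dy=0 .
\ee
From now on, $\Phi_k$, $\psi_k$, $F$, $\Rr$ and $D$ refer to these centers unless stated otherwise.

Let $C_0=1+\max_{[0,T]}\Hh(a,V)$, and let $c_0>0$ be small. A number $r_1\in(0,r_0/2]$ will be fixed in Step 5. Let $T_\delta\le T$ be the largest time up to which \eqref{mod} has a continuous solution with
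\be\label{boot}
\E\le e_\delta+C_0,\qquad|\xi-a|\le r_1,\qquad\|\Phi_k'-\Theta_k'\|_{L^2(-2,2)}\le c_0 .
\ee
The last condition keeps $\int\zeta_0\Phi_k'$ away from zero. So the implicit function theorem applies to \eqref{mod}, and $\xi\in H^1(0,T_\delta)$.

At $t=0$, Proposition \ref{pro:coer} applies with centers $a(0)$, and \eqref{prep} gives an excess of at most $\eta+o(1)$. If $\eta_0$ is small, \eqref{mod} therefore has a solution with $|\xi(0)-a(0)|\le w$, the inequalities \eqref{boot} are strict at $t=0$, and
\be\label{R0}
\Rr(0)\le\eta+o(1).
\ee

Let $t\le T_\delta$. By \eqref{mod}, $\varphi-j_k\pi$ has a zero $z_k=\xi_k+w\tau_k$ with $|\tau_k|\le1$. By \eqref{boot}, Proposition \ref{pro:coer} applies with the centers $z$. Write $D_z$ for the corresponding deviation. Condition \eqref{mod} gives $|\int\zeta_0(y)\Theta_k(y-\tau_k)\,dy|\le CD_z+o(1)$. Since $\Theta_k$ is odd and $|\Theta_k'|$ is bounded below on $[-2,2]$, we get $|\tau_k|\le CD_z+o(1)$. As $\Theta_k''\in L^2$, this implies $D\le CD_z+o(1)$.

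Moving the centers by at most $w$ changes $\Rr$ by $o(1)$, and it changes $F$ by $O(1)$ in the seminorm $[\,\cdot\,]$. Using \eqref{Fstar}, we conclude that on $[0,T_\delta]$, for each fixed $r>0$,
\be\label{coer2}
D^2+\int_{U_r}|\nabla(f-F)|^2\le C_1\Rr+o(1),\qquad[f-F]\le C .
\ee
The constant $C_1$ does not depend on $r_1$. The bounds \eqref{apriori} hold as well. With \eqref{energy}, they give
\be\label{diss}
\nu\int_0^{T_\delta}\|m_t\|^2\,dt\le C .
\ee

We introduce
\[
Z^2=\max(\Rr,0)+|\xi-a|^2,\qquad\N=\|m_t+Xm_x\|,\qquad s_k=\dot\xi_k-V_k,
\]
\[
J_k=(\psi_k,p+X\varphi_x),\qquad K_k=(\psi_k,\varphi_x-\psi_k).
\]
Then $|J_k|+|K_k|\le CD+o(1)\le CZ+o(1)$. In estimates involving time derivatives, $o(1)$ denotes a function that tends to zero in $L^2(0,T_\delta)$. We write $g\simeq g'$ if, uniformly in $t\le T_\delta$,
\[
\Big|\int_0^t(g-g')\,dt'\Big|\le C\int_0^t\big(Z^2+\sqrt\nu\,\N Z\big)\,dt'+o(1).
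\]
The quantities $s_k$, $J_k$ and $K_k$ are linear in the perturbation, so they are not negligible in this sense. The proof consists in making them cancel.

\medskip
\emph{Step 2. Velocity of the cores.} Let $\zeta(t,y)$ be of class $C^1$, with compact support in $y$. The chain rule gives
\be\label{kin}
(\zeta^{(k)},\varphi_t+X\varphi_x)=w\frac d{dt}\int\zeta\Phi_k-w\int\zeta_t\Phi_k-s_k\int\zeta\Phi_k' .
\ee
Since $\|\eps(\zeta^{(k)})_x\|\le C/L$, Lemma \ref{lem:p} and \eqref{diss} show that
\be\label{kin2}
(\zeta^{(k)},\varphi_t+X\varphi_x)=(\zeta^{(k)},p+X\varphi_x)+o(1).
\ee
With $\zeta=\zeta_0$, we obtain
\be\label{s}
|s_k|\le CZ+o(1).
\ee
In particular, $\xi$ is bounded in $H^1(0,T_\delta)$.

Next, take $\zeta$ within $\varsigma$ of $\Theta_k'$ in $L^2(dy)$, uniformly in time, and let $\varsigma\to0$ after $\delta\to0$. The function $\Phi_k$ is bounded on the support of $\zeta$. So the terms of \eqref{kin} with a factor $w$ disappear after integration in time. Also $\int\zeta\Phi_k'=I_k+O(D+\varsigma)+o(1)$. For any function $\theta(t)$ bounded in $C^1$, we get
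\be\label{K1}
\theta J_k\simeq-\theta I_ks_k,\qquad\sqrt\nu\,\theta\,(\psi_k,\varphi_t+X\varphi_x)\simeq\sqrt\nu\,\theta J_k .
\ee

\medskip
\emph{Step 3. The force.} We will apply \eqref{mom} to $X$ and to the dilation field
\[
\widetilde X=\sum_kb_k(t)\,(x-\xi_k(t))\,\tilde\chi_k,\qquad\tilde\chi_k=\chi\Big(\frac{x-a_k(t)}{r_1}\Big),\qquad b_k=\frac{2V_k\dot V_k}{\kappa_k}.
\]
Both fields are affine on $|x-\xi_k|\le r_1$. Let $Y$ be either of them. We claim that
\be\label{force}
\frac12\int Yf_x\,|\partial_x|f\simeq-\sum_k\Big(Y(\xi_k)\,\partial_kW(\xi)+\frac{M_k}2Y_x(\xi_k)\Big).
\ee
Write $f=F+h$. By \eqref{coer2}, $\mathcal B_Y(h,h)\simeq0$. In view of Lemma \ref{lem:force}, it suffices to show that $\int_0^t\mathcal B_Y(F,h)\,dt'\to0$ uniformly in $t\le T_\delta$.

Along a subsequence, $T_\delta\to T_0$ and $\xi$ converges uniformly to some curves $\xi^0$. By \eqref{coer2}, we may also assume that $h$ converges weakly$^*$ in $L^\infty(0,T_0;H^{1/2}(\R))$ to some $h^0$ supported in $\overline\omega$. By \eqref{Fstar}, it is enough to prove that $h^0=0$.

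Let $\zeta\in C_c^\infty((0,T_0)\times\omega)$ be supported away from the curves $\xi^0$. By Proposition \ref{pro:coer}, $|\sin\varphi|$ is bounded below on its support. Multiply \eqref{eqp} by $2w\zeta/\sin\varphi$ and integrate by parts in the terms $p_t$ and $(n\varphi_x)_x$. Since $w=\Lambda/L$, all the local terms are $O(1/L)$. For the term containing $p\varphi_t$, this uses Lemma \ref{lem:p} with $g=p\zeta\cos\varphi/\sin^2\varphi$. Hence $\iint\zeta\sqrt n\,|\partial_x|f\to0$. The factor $\sqrt n$ can be dropped, because
\[
\int m_3^2\,\big||\partial_x|f\big|\le\|m_3\|_\infty\,\frac{\eps L}\Lambda\,\|p\|\,\|m_x\|\to0 .
\]
Also $\iint\zeta\,|\partial_x|F\to0$. So, for almost every $t$, $|\partial_x|h^0(t)=0$ in $\omega$ minus $N$ points. Points have zero capacity, hence $[h^0(t)]=0$. This proves \eqref{force}.

Finally, Lemma \ref{lem:p} with $g=Y_xp$ gives
\be\label{stress}
(Y_xp,\varphi_t)+\frac\Lambda2\int Y_x\big(|m_x|^2-p^2\big)\simeq\frac\Lambda2\int Y_x\big(\varphi_x^2+p^2\big).
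\ee
The part of this integral coming from $\{\min_k|x-\xi_k|\ge r_1\}$ is $O(D^2)+o(1)$.

\medskip
\emph{Step 4. Evolution of the excess.} The last term in \eqref{energy} is $\simeq0$. Indeed, it vanishes if $\nu_0=0$. Otherwise, \eqref{jac}, \eqref{diss} and an integration by parts show that its time integral is $O(\eps)$.

We now subtract \eqref{mom}, with $Y=X$, from \eqref{energy}. The derivatives of $\chi_k$ are supported away from the cores. Using \eqref{force} and \eqref{stress}, we obtain
\[
\dot\Rr\simeq-(\nu m_t-um_x,\,m_t+Xm_x)-\sum_k\dot V_k\big(\Pi[\chi_k]-V_kI_k\big)-\sum_k\partial_kW(\xi)\,s_k .
\]
The first term equals $-\nu\N^2+((\nu X+u)m_x,\,m_t+Xm_x)$. Put $u_k=u(t,a_k(t))$. By the definition of $D$ and by \eqref{K1}, this term is
\[
\simeq-\nu\N^2+\sum_k(\nu V_k+u_k)J_k .
\]
For the second term, write $p=-X\varphi_x+(p+X\varphi_x)$ and expand around $\psi_k$:
\be\label{Pk}
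\Pi[\chi_k]=V_kI_k+2V_kK_k-J_k+O(D^2)+o(1).
\ee
The same expansion holds for $\Pi[\tilde\chi_k]$. Using \eqref{K1} once more, we arrive at
\be\label{dR}
\dot\Rr\simeq-\nu\N^2-\sum_k\Big\{(\nu V_k+u_k+\dot V_k)I_k+\partial_kW(\xi)\Big\}s_k-\sum_k2V_k\dot V_kK_k .
\ee

\medskip
\emph{Step 5. The dilation identity.} The field $\widetilde X$ vanishes at the centers, and $\Lambda\int|x-\xi_k|\psi_k^2\to0$. Hence $|\Pi[\widetilde X]|\le Cr_1D^2+o(1)$, with $C$ independent of $r_1$. By \eqref{coer2}, we can fix $r_1$ so small that
\be\label{small}
|\Pi[\widetilde X]|\le\frac12\max(\Rr,0)+o(1).
\ee
For the same reason, $(\nu m_t-um_x,\widetilde Xm_x)\simeq0$.

We have $\widetilde X_t=-\sum_kb_k\dot\xi_k\tilde\chi_k+O(\min_k|x-\xi_k|)$. So \eqref{Pk} and \eqref{s} give
\[
\Pi[\widetilde X_t]\simeq-\sum_kb_k\big(V_k^2I_k+2V_k^2K_k-V_kJ_k+V_kI_ks_k\big).
\]
Expanding in the same way,
\[
\frac\Lambda2\int\widetilde X_x\big(\varphi_x^2+p^2\big)\simeq\sum_kb_k\Big(\frac{1+V_k^2}2(I_k+2K_k)-V_kJ_k\Big).
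\]
By \eqref{force}, the stray field contributes $-\frac12\sum_kb_kM_k$. We insert these three expressions in \eqref{mom}. The terms of order zero cancel, because $\kappa_kI_k=M_k$. The terms in $J_k$ cancel as well. What remains is
\be\label{dil}
\frac d{dt}\Pi[\widetilde X]\simeq\sum_kb_k\big(\kappa_kK_k-V_kI_ks_k\big).
\ee

\medskip
\emph{Step 6. End of the proof.} We add \eqref{dR} and \eqref{dil}. By the choice of $b_k$, the terms in $K_k$ cancel. Moreover,
\[
\dot V_kI_k+b_kV_kI_k=\frac d{dt}\frac{M_kV_k}{1-V_k^2}.
\]
Hence the coefficient of $-s_k$ is
\[
\frac d{dt}\frac{M_kV_k}{1-V_k^2}+M_k\frac{\nu V_k+u_k}{1-V_k^2}+\partial_kW(\xi).
\]
By \eqref{ODE}, it equals $\partial_kW(\xi)-\partial_kW(a)+o(1)=O(Z)+o(1)$. In view of \eqref{s}, we have proved that
\[
\frac d{dt}\Big(\Rr+\Pi[\widetilde X]+|\xi-a|^2\Big)\simeq-\nu\N^2 .
\]
We integrate this relation and use \eqref{R0}, \eqref{small} and $\Rr\ge-o(1)$. After absorbing $\sqrt\nu\,\N Z$ by Young's inequality, we get
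\[
Z^2(t)\le C\eta+o(1)+C\int_0^tZ^2\,dt' .
\]
By Gronwall's lemma,
\be\label{final}
\sup_{[0,T_\delta]}Z^2\le C\eta+o(1).
\ee
By \eqref{Pk}, $\E-e_\delta=\Hh(a,V)+O(Z)+o(1)$. Together with \eqref{coer2}, this shows that all the inequalities in \eqref{boot} are strict on $[0,T_\delta]$ when $\eta_0$ and $\delta$ are small. Therefore $T_\delta=T$.

Fix a small $r>0$. On $\{\min_k|x-\xi_k(t)|\ge r\}$, Proposition \ref{pro:coer} shows that $m_1\to c$ and $m_3\to0$ uniformly. By continuity, $m_2$ keeps its initial sign on each connected component of this space-time set. Hence $\|m_\delta(t)-m^{\xi(t)}\|_{L^1}\to0$ uniformly in $t$, and \eqref{final} gives the first assertion.

If $\eta=0$, then $Z\to0$ and $D\to0$ uniformly. This gives the convergence of the momentum and of the energy. It also gives $\Phi_k'\to\Theta_k'$ in $L^2_{\rm loc}$, which is the contraction of the core stated in the introduction.
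\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
For $N=1$ we have $W(a)=-\frac{M_1}2\log(2-2a^2)$, so \eqref{ODE} takes the stated form. The function $W$ is bounded below and tends to infinity as $|a|\to1$. The kinetic part of $\Hh$ is at least $\frac{M_1}2\big(\frac1{1-V^2}-1\big)$. Along a solution, on bounded time intervals,
\[
\frac d{dt}\Hh=-M_1\frac{V(\nu_0V+u)}{1-V^2}\le C(C+\Hh).
\]
So $(a,V)$ stays in a compact subset of $(-1,1)^2$, and Theorem \ref{thm:dyn} applies for every $T$.
\end{proof}

\appendix
\section{The core of the N\'eel wall}

\begin{proof}[Proof of Lemma \ref{lem:core}]
\emph{Step 1. Existence.} Let $g_0=\frac12\log(1+y^2)$. Among odd functions $\vartheta$ with $\vartheta'\in L^2(\R)$, we minimize
\[
\frac12\int\vartheta'^2+\frac14[h]^2-\frac12\int\frac h{1+y^2},\qquad h=\vartheta^2-g_0 .
\]
Here $[h]$ is the homogeneous $H^{1/2}$ seminorm, which controls the BMO norm. The functional is finite for $\vartheta=\operatorname{sgn}(y)\sqrt{g_0}$. If $\bar h$ is the mean of $h$ over $(0,\frac1{2\pi})$, then
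\[
\int\frac{|h-\bar h|}{1+y^2}\le C[h],\qquad -C\le\bar h\le\frac1{2\pi}\int\vartheta'^2 .
\]
So the functional is coercive. The BMO bound also makes the linear term continuous along minimizing sequences. Hence a minimizer exists, and we may assume that $\vartheta\ge0$ on $(0,\infty)$. It satisfies
\[
-\vartheta''=\rho\,\vartheta,\qquad\rho:=\frac1{1+y^2}-|\partial_y|h ,
\]
and a local bootstrap shows that $\vartheta$ and $\rho$ are smooth. Since $[g_0]=\infty$, $\vartheta$ is not identically zero. Thus $\vartheta>0$ on $(0,\infty)$.

\emph{Step 2. Sign and mass of $\rho$.} Let $g(y,z)=\log|(y,z+1)|+h(y,z)$ be the Poisson extension of $\vartheta^2$ to $z>0$. The harmonic function $R=\partial_zg$ has boundary values $\rho$. On $z=0$,
\[
\partial_zR=-(\vartheta^2)''=2\vartheta^2\rho-2\vartheta'^2 .
\]
So $\partial_zR\le0$ wherever $\rho<0$, and the even reflection of the negative part $R_-$ is subharmonic in the plane. On the other hand, $R_-\le|\partial_zh|\in L^2(\R^2_+)$. The mean value inequality gives $R_-=0$.

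Since $\nabla h$ is harmonic and square integrable, $zR(0,z)\to1$ as $z\to\infty$. By Herglotz's representation, $R$ is the Poisson integral of $\rho$, and $\int\rho=\pi$.

\emph{Step 3. Estimates.} The function $\vartheta$ is concave and positive on $(0,\infty)$. Hence $0\le y\vartheta'\le\vartheta$, and
\[
\vartheta(y)\int_y^\infty\rho\le\int_y^\infty\rho\,\vartheta=\vartheta'(y),
\]
which gives the tail bound. Also $(\vartheta^2)''\le2\vartheta'(0)^2$, so $g_{yy}\le2\vartheta'(0)^2$. Therefore
\[
\rho(y)=R(y,1)+\int_0^1g_{yy}\,dz\le1+2\vartheta'(0)^2 .
\]
The harmonic functions $g$ and $\frac1\pi\int\log\frac{|(y-y',z)|}{|y'|}\,\rho(y')\,dy'$ have the same $z$-derivative, are even in $y$, and vanish at the origin. So they coincide, which proves \eqref{core}.

The formula in \eqref{core} and the bounds on $\rho$ give $\vartheta^2=\log|y|+O(1)$. In particular, $\vartheta$ is unbounded, so $\vartheta'>0$ by concavity. Since $\vartheta\vartheta'\to0$ at infinity, $\int\rho\,\vartheta^2=\int\vartheta'^2$. Then $\int\vartheta''^2\le\|\rho\|_\infty\int\rho\,\vartheta^2<\infty$.

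\emph{Step 4. The mass.} Multiply $-\vartheta''=\rho\,\vartheta$ by $Y\vartheta'$, where $Y=y\,\chi(y/r)$. Using \eqref{core} and symmetrizing, we find
\[
\frac12\int Y'\vartheta'^2=\frac12\int\rho\,Y\,(\vartheta^2)'=\frac1{4\pi}\iint\frac{Y(y)-Y(y')}{y-y'}\,\rho(y)\rho(y')\,dy\,dy' .
\]
Letting $r\to\infty$, we obtain $\int\vartheta'^2=\frac\pi2$ by dominated convergence.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AS} F. Alouges, A. Soyeur, \emph{On global weak solutions for Landau-Lifshitz equations: existence and nonuniqueness}, Nonlinear Anal. \textbf{18} (1992), 1071--1084.
\bibitem{CLMMP} A. Capella, V. Linse, C. Melcher, L. Morales, R. G. Plaza, \emph{Time-periodic oscillating N\'eel walls in ferromagnetic thin films}, arXiv:2602.11420.
\bibitem{CMMP1} A. Capella, C. Melcher, L. Morales, R. G. Plaza, \emph{Nonlinear stability of static N\'eel walls in ferromagnetic thin films}, arXiv:2309.04432.
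\bibitem{CMMP2} A. Capella, C. Melcher, L. Morales, R. G. Plaza, \emph{Stability of moving N\'eel walls in ferromagnetic thin films}, arXiv:2409.04023.
\bibitem{CMO} A. Capella, C. Melcher, F. Otto, \emph{Wave-type dynamics in ferromagnetic thin films and the motion of N\'eel walls}, Nonlinearity \textbf{20} (2007), 2519--2537.
\bibitem{CIM} R. C\^ote, R. Ignat, E. Miot, \emph{A thin-film limit in the Landau-Lifshitz-Gilbert equation relevant for the formation of N\'eel walls}, arXiv:1406.2709.
\bibitem{DKO} A. DeSimone, H. Kn\"upfer, F. Otto, \emph{2-d stability of the N\'eel wall}, Calc. Var. Partial Differential Equations \textbf{27} (2006), 233--253.
\bibitem{DKMO} A. DeSimone, R. V. Kohn, S. M\"uller, F. Otto, \emph{Repulsive interaction of N\'eel walls, and the internal length scale of the cross-tie wall}, Multiscale Model. Simul. \textbf{1} (2003), 57--104.
\bibitem{GSS} M. Grillakis, J. Shatah, W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry, I}, J. Funct. Anal. \textbf{74} (1987), 160--197.
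\bibitem{Hu} A. Huber, \emph{Time-periodic N\'eel wall motions}, arXiv:1006.4768.
\bibitem{IM1} R. Ignat, R. Moser, \emph{Interaction energy of domain walls in a nonlocal Ginzburg-Landau type model from micromagnetics}, Arch. Ration. Mech. Anal. \textbf{221} (2016), 419--485.
\bibitem{IM2} R. Ignat, R. Moser, \emph{Separation of domain walls with nonlocal interaction and their renormalised energy by $\Gamma$-convergence in thin ferromagnetic films}, arXiv:2007.05327.
\bibitem{IO} R. Ignat, F. Otto, \emph{A compactness result in thin-film micromagnetics and the optimality of the N\'eel wall}, J. Eur. Math. Soc. \textbf{10} (2008), 909--956.
\bibitem{Je1} R. L. Jerrard, \emph{Vortex dynamics for the Ginzburg-Landau wave equation}, Calc. Var. Partial Differential Equations \textbf{9} (1999), 1--30.
\bibitem{Je2} R. L. Jerrard, \emph{Defects in semilinear wave equations and timelike minimal surfaces in Minkowski space}, Anal. PDE \textbf{4} (2011), 285--340.
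\bibitem{KMM} M. Kurzke, C. Melcher, R. Moser, \emph{Vortex motion for the Landau-Lifshitz-Gilbert equation with spin-transfer torque}, SIAM J. Math. Anal. \textbf{43} (2011), 1099--1121.
\bibitem{Lin} F.-H. Lin, \emph{Vortex dynamics for the nonlinear wave equation}, Comm. Pure Appl. Math. \textbf{52} (1999), 737--761.
\bibitem{Me1} C. Melcher, \emph{The logarithmic tail of N\'eel walls}, Arch. Ration. Mech. Anal. \textbf{168} (2003), 83--113.
\bibitem{Me2} C. Melcher, \emph{Thin-film limits for Landau-Lifshitz-Gilbert equations}, SIAM J. Math. Anal. \textbf{42} (2010), 519--537.
\bibitem{Mu} B. Muckenhoupt, \emph{Hardy's inequality with weights}, Studia Math. \textbf{44} (1972), 31--38.
\bibitem{We} M. I. Weinstein, \emph{Modulational stability of ground states of nonlinear Schr\"odinger equations}, SIAM J. Math. Anal. \textbf{16} (1985), 472--491.
\end{thebibliography}

\nd\textbf{Correction.} In Step 3 of the proof of Proposition \ref{pro:coer}, the displayed inequality should read
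\[
\E\ge\frac12A-\frac14\|\varphi_x\|^2-\frac{CA}L+e_\delta-C\ge\frac18A+e_\delta-C .
\]

\end{document}
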